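\documentclass[prb,twocolumn,aps]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\im}{\operatorname{Im}}
\begin{document}

\title{Porter-Thomas statistics to all orders of multiple scattering:
a proof for photoelectron and diffuse low-energy electron diffraction
by random clusters}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Intensities diffracted by a three-dimensional cluster of randomly
placed point scatterers are analyzed through the exact multiple
scattering equations. In the short-wavelength limit, at any fixed
optical thickness, the pattern of a single cluster is proved to be
locally a Gaussian random wave, with a covariance given by radiative
transfer. No paraxial, weak-scatterer or random-phase approximation is
made. The result holds for every absorbing phase shift, and in measure
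over the elastic ones. Plane-wave illumination gives the Porter-Thomas
law, while an internal emitter gives a Rice law. An exact curve for a
standard correlation factor is also obtained.
\end{abstract}

\maketitle

Waves that have been scattered many times tend to look alike, whatever
the system that produced them. Porter and Thomas described their
intensities by a $\chi^2$ distribution,\cite{porter} and Berry proposed
that a chaotic wavefunction behaves locally as a Gaussian superposition
of plane waves.\cite{berry} De Andres and Verg\'es brought these ideas
to Low Energy Electron Diffraction (LEED), its diffuse version (DLEED)
and Photoelectron Diffraction (PED).\cite{av1,av2} They found that
computed and measured intensities are close to the $\chi^2_2$ law,
$P(x)=e^{-x}$, and explained this by the resemblance between the
multiple scattering (MS) series and Berry's superposition. The
resemblance does not amount to a derivation. The phases of all the paths
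are fixed by the same atomic coordinates, a path may return to an atom
any number of times, and the series need not converge.

The same difficulty is known in optics as the Gaussian conjecture for
speckle. For single scattering the exponential law goes back to
Rayleigh, and it has been proved for broad classes of point
processes.\cite{bjorklund} With MS it is obtained by keeping a class of
diagrams, without a bound on the remainder.\cite{shapiro} Kogan and
Kaveh included the coherent wave in this way.\cite{kogan} The strongest
proofs we know are those of Bal and Nair,\cite{balnair} which follow
Refs.~\onlinecite{bkr,garnier,gu}. They concern paraxial equations,
where the wave advances along one axis and is never scattered back.
Gaussian limits have also been proved for layered media and rough
interfaces,\cite{layered} for randomly perturbed chaotic
dynamics,\cite{ingremeau} and for the small corrections to an effective
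medium of point scatterers at fixed energy.\cite{figari} For the
three-dimensional Schr\"odinger equation with static disorder, the
kinetic limits of Spohn, Erd\H{o}s and Yau, and Eng and Erd\H{o}s give
the mean phase-space density, but not the distribution of
intensities.\cite{kinetic}

In this letter the distribution is derived from the full MS equations
in three dimensions, with backscattering and repeated visits included.
To our knowledge this has not been done before. The system is a random
cluster like the one studied numerically, in single scattering, in
Ref.~\onlinecite{av1}. The method avoids summing the MS series. We build
a trial wave whose statistics can be computed, show that it almost
solves the equations, and use flux conservation to compare it with the
true wave.

Let the cluster have radius $R$, which we take as the unit of length,
and put $\kappa=kR$. Fix $b>0$ and a Lipschitz probability density
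$\rho$ on $\mathbb{R}^3$ supported in the unit ball $B$. The atoms
$\Pi=\{y_j\}$ form a Poisson process of intensity
$\nu(dy)=b\kappa^2\rho(y)dy$, and $\E$ denotes expectation. Each atom is
an $s$-wave scatterer of amplitude $\tau/k$, where
\[
\tau=\frac{s-1}{2i},\qquad s=e^{2i\delta},\qquad |s|\le 1 .
\]
Thus $|\tau|\le1$ and $\im\tau-|\tau|^2=(1-|s|^2)/4$. Elastic atoms have
$|s|=1$, and $|s|<1$ accounts for inelastic losses. As
$\kappa\to\infty$, the ratio of $R$ to the mean free path stays fixed
and is proportional to $b$, which may be arbitrarily large. With
$g(y,z)=e^{i\kappa|y-z|}/(\kappa|y-z|)$, the exact MS equations
are\cite{foldy,lorent}
\begin{equation}
q_i=\tau\Big[u(y_i)+\sum_{j\ne i}g(y_i,y_j)\,q_j\Big]. \tag{1}
\end{equation}
For PED the source is $u(y)=g(y,0)$. For DLEED it is
$u(y)=\kappa^{-1}e^{i\kappa\theta_0\cdot y}$, with $|\theta_0|=1$. The
far-field amplitude in the direction $\theta$ is
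\begin{equation}
\Psi(\theta)=\Psi_0+\Phi q(\theta),\qquad
\Phi q(\theta)=\sum_j v_\theta(y_j)\,q_j , \tag{2}
\end{equation}
where $v_\theta(y)=e^{-i\kappa\theta\cdot y}$, and $\Psi_0$ is $1$ for
PED and $0$ for DLEED. The measure $d\theta$ on directions has total
mass one.

The limiting wave is described by classical quantities. To a segment or
half-line $\ell$ we attach the factor
\begin{equation}
a(\ell)=\exp\Big(2\pi i b\tau\int_\ell\rho\Big), \tag{3}
\end{equation}
so that $|a|^2=\exp(-\mu\int_\ell\rho)\le1$, with $\mu=4\pi b\im\tau$.
We write $a(y,z)$ for the segment from $z$ to $y$, and $a_\theta(y)$ for
the half-line leaving $y$ in the direction $\theta$. Let $a_{\rm in}(y)$
be $a(y,0)$ for PED and $a_{-\theta_0}(y)$ for DLEED. The function
$J_0=\kappa^2|u\,a_{\rm in}|^2$ does not depend on $\kappa$. The
integral equation of radiative transfer is $J=J_0+\cL J$, with
\begin{equation}
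\cL J(y)=b|\tau|^2\int\frac{|a(y,z)|^2}{|y-z|^2}J(z)\rho(z)\,dz . \tag{4}
\end{equation}
Polar coordinates about $z$, together with $4\pi b|\tau|^2\le\mu$, give
\begin{equation}
b|\tau|^2\!\int\frac{|a(y,z)|^2}{|y-z|^2}\rho(y)\,dy
\le 1-\!\int|a_\theta(z)|^2d\theta\le\beta , \tag{5}
\end{equation}
where $\beta=1-\exp(-8\pi b\max\rho)<1$. Hence $\cL$ has norm at most
$\beta$ on $L^1(\rho)$, and $J=\sum_n\cL^nJ_0$ converges uniformly for
$|s|\le1$. Let $Z_\theta(\xi)$ be the centered circular complex Gaussian
field with
$\E Z_\theta(\xi)\overline{Z_\theta(\xi')}=\cC_\theta(\xi-\xi')$, where
\begin{equation}
\cC_\theta(\xi)=b|\tau|^2\int e^{-i\xi\cdot y}
|a_\theta(y)|^2J(y)\rho(y)\,dy . \tag{6}
\end{equation}
This is a random superposition of plane waves of the kind proposed by
Berry. We put $\sigma(\theta)=\cC_\theta(0)$ and
$m(\theta)=\Psi_0\,a_\theta(0)$.

Our result can now be stated. Let the detector cover a closed set $D$ of
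directions, which for DLEED must not contain $\theta_0$. Fix vectors
$\omega_1,\dots,\omega_p$, and let $\theta^l$ be $\theta$ rotated about
$\omega_l$ by the angle $|\omega_l|/\kappa$. Let $f(\theta,z)$ be
continuous on $D\times\mathbb{C}^p$ and bounded by a multiple of
$1+|z|^2$. Define
\begin{multline}
\Delta_\kappa(s)=\E\,\Big|\int_D
f\big(\theta,\{\Psi(\theta^l)\}_l\big)d\theta\\
-\int_D\E f\big(\theta,\{m(\theta)+Z_\theta(\omega_l\times\theta)\}_l\big)
d\theta\Big| . \tag{7}
\end{multline}
{\it For every $b$ and $\rho$, for both sources, and as
$\kappa\to\infty$:}

(i) {\it $\Delta_\kappa(s)\to0$ for every $|s|<1$;}

(ii) {\it $\int_0^\pi\Delta_\kappa(e^{2i\delta})\,d\delta\to0$.}

\noindent
The absolute value in Eq.~(7) is inside the expectation. The statement
therefore concerns the histogram collected over directions from one
cluster, as in an experiment. In (ii) all the atoms share one real phase
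shift. In the proof, $C$ denotes constants depending only on $b$ and
$\rho$, and $\Lambda=\ln\kappa\ge1$.

We begin with flux conservation. For $\tau\ne0$, Eq.~(1) reads
$\Gamma q=u$, where $\Gamma=\tau^{-1}-G$ and $G$ has entries
$g(y_i,y_j)$ off the diagonal and zeros on it. We have
$\im\tau^{-1}=-1-\gamma$, with $\gamma=(1-|s|^2)/(4|\tau|^2)$, and
$\im g(y,z)=\int\overline{v_\theta(y)}v_\theta(z)d\theta$. Hence every
vector $w$ satisfies
\begin{equation}
\gamma\|w\|^2+\|\Phi w\|^2=-\im\, w^*\Gamma w , \tag{8}
\end{equation}
the norms being those of $\ell^2$ and $L^2(d\theta)$. For $|s|<1$ it
follows that
\begin{equation}
\|w\|\le\gamma^{-1}\|\Gamma w\|,\qquad
\|\Phi w\|^2\le\gamma^{-1}\|\Gamma w\|^2 , \tag{9}
\end{equation}
whatever the positions of the atoms. For $|s|=1$, $\Gamma w=0$ implies
$\Phi w=0$. The outgoing wave $\sum_jw_jg(\cdot,y_j)$ then vanishes by
Rellich's lemma, so $w=0$. Thus Eq.~(1) has a unique solution for all
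$|s|\le1$, the case $\tau=0$ being trivial.

Next we treat propagation through the averaged medium. Let
$Th(y)=\int g(y,x)h(x)\nu(dx)$. The outgoing free resolvent on
$\mathbb{R}^3$ obeys
$\|\chi(-\nabla^2-\kappa^2-i0)^{-1}\chi\|_{L^2\to L^2}\le C_\chi/\kappa$
for every smooth $\chi$ of compact support.\cite{dz} Therefore
$\|T\|\le C$ on $L^2(\nu)$, and
\begin{equation}
\int\Big|\int v_\theta h\,d\nu\Big|^2d\theta
=\im\int\bar h\,Th\,d\nu\le C\int|h|^2d\nu . \tag{10}
\end{equation}
Let $U=Ae^{i\kappa S}$ be either a plane wave ($A=1$, $S=\theta\cdot x$)
or a spherical wave ($A=1/|x-z|$, $S=|x-z|$, $z\in B$). Let $\ell(y)$ be
the half-line or segment along which it reaches a point $y\in B$,
$y\ne z$. For Lipschitz $w$ supported in $B$ we claim that
\begin{equation}
\kappa^2\!\!\int\! g(y,x)U(x)w(x)dx
=U(y)\Big[2\pi i\!\int_{\ell(y)}\!\!w+o(1)\Big], \tag{11}
\end{equation}
and that the $o(1)$ term is at most $C$ times the Lipschitz constant of
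$w$.

To see this, use the coordinates $t=|y-x|+S(x)-S(y)$, $\eta=|y-x|-t/2$
and the azimuth $\phi$ about $\ell(y)$. They are parabolic coordinates
in the first case and prolate spheroidal ones in the second. In both,
$A(x)dx/|y-x|=A(y)\,dt\,d\eta\,d\phi$. The left side of Eq.~(11) is thus
$\kappa U(y)\int_0^\infty e^{i\kappa t}F(t)dt$, where
$F=\iint w\,d\eta\,d\phi$ and $F(0)=2\pi\int_{\ell(y)}w$. Only
$0\le\eta\le2$ contributes. The curves of fixed $\eta$ and $\phi$ are
convex plane curves, so their length inside $B$ is at most $2\pi$. Hence
$F$ is absolutely continuous, and $\int|F'|$ is at most $C$ times the
Lipschitz constant. Integration by parts gives Eq.~(11) with the
remainder $i\int e^{i\kappa t}F'dt$, which tends to zero by the
Riemann-Lebesgue lemma.

Define the attenuated propagator by $K(y,z)=g(y,z)a(y,z)$ for
$|y-z|>1/\Lambda$, and $K=0$ otherwise. Let $c_0=K(\cdot,0)$ for PED and
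$c_0=u\,a_{\rm in}$ for DLEED. With $T$ acting on the first variable of
$K$, put
\begin{align}
\epsilon_0&=c_0-u-\tau Tc_0 ,\notag\\
\epsilon_1&=K-g-\tau TK , \tag{12}\\
\epsilon_2(\theta,z)&=[1-a_\theta(z)]v_\theta(z)
+\tau\!\int\! v_\theta(x)K(x,z)\nu(dx).\notag
\end{align}
Then $\int|\epsilon_0|^2d\nu$, $\int|\epsilon_1(y,z)|^2\nu(dy)$ and
$\int|\epsilon_2(\theta,z)|^2d\theta$ are bounded by $C$, and they tend
to zero for every $z\in B$. Indeed, the cutoff changes $K(\cdot,z)$ by
$O(\Lambda^{-1/2})$ in $L^2(\nu)$, so it may be ignored, by $\|T\|\le C$
and Eq.~(10). Apply Eq.~(11) with $w=\rho\,a_{\rm in}$ for $\epsilon_0$
and with $w=\rho\,a(\cdot,z)$ for the other two, taking $U=v_\theta$ and
$y=z$ for $\epsilon_2$. These functions are uniformly Lipschitz. The
leading terms cancel, because the derivative of $a$ along a ray is
$2\pi ib\tau\rho a$, and dominated convergence applies to the
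remainders.

The fluctuations about the averaged medium are expressed by Wiener-It\^o
integrals. For $h(x_1,\dots,x_n)$ and a subset of its variables, sum
those variables over distinct points of $\Pi$ and integrate each of the
others against $-\nu$. Adding over all subsets defines $W_n(h;\Pi)$, with
$W_0(h)=h$. Writing $\Pi\pm x$ for the addition or removal of a point,
the definition gives
\begin{gather}
W_n(h;\Pi+y)=W_n(h)+\sum_{j=1}^nW_{n-1}(h|_{x_j=y}), \tag{13}\\
\sum_{x\in\Pi}W_n\big(h(x,\cdot);\Pi-x\big)\hspace{32mm}\notag\\
\hspace{12mm}=W_{n+1}(h)+W_n\Big(\int h(x,\cdot)\nu(dx)\Big), \tag{14}
\end{gather}
where an omitted configuration is $\Pi$.

We use two standard facts.\cite{last} The first is Mecke's formula,
$\E\sum_{y\in\Pi}H(y,\Pi-y)=\int\E H(y,\Pi)\nu(dy)$ for $H\ge0$. The
second is the moment formula. For bounded kernels, $\E\prod_lW_{n_l}(h_l)$
is a sum over the partitions of all the variables into blocks of size at
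least two, no block containing two variables of one kernel. Each term is
the $\nu$-integral of $\prod_lh_l$, with the variables in each block
identified. For two factors this extends to $L^2$ kernels. In particular
different orders are orthogonal, and
$\E|W_n(h)|^2\le n!\int|h|^2d\nu^n$.

Our kernels are the chains
\begin{multline}
c_n(y;x_1,\dots,x_n)\\
=\tau^nK(y,x_1)K(x_1,x_2)\cdots K(x_{n-1},x_n)c_0(x_n), \tag{15}
\end{multline}
which satisfy
\begin{equation}
|c_n|\le\Big(\frac{\Lambda}{\kappa}\Big)^{n+1},\quad
\int|c_n(y;\cdot)|^2d\nu^n\le\frac{\cL^nJ_0(y)}{\kappa^2}. \tag{16}
\end{equation}
If $h$ is a function of one point, $hc_n$ will mean the kernel
$h(x)c_n(x;x_1,\dots,x_n)$ of $n+1$ variables. Put
$Y_n(\theta)=\tau W_n(v_\theta a_\theta c_{n-1})$ for $n\ge1$.

We now show that these variables become Gaussian. Take $\theta\ne\theta'$,
both different from $\pm\theta_0$ in the DLEED case. Consider the
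expectation of a product of factors $Y_n(\theta^l)$, $Y_n(\theta'^l)$ and
their conjugates, with $V$ variables in all. The product of the kernels
is at most $(\Lambda/\kappa)^V$, and $\nu$ has mass $b\kappa^2$. A
partition with a block of size three or more has at most $(V-1)/2$
blocks, so it contributes $O(\Lambda^V/\kappa)$. Only pairings remain.

The kernel of $Y_n(\theta^l)$ has the form
$\kappa^{-n}e^{i\kappa\Theta}A_\kappa$, with
\begin{equation}
\Theta=-\theta\cdot x_1+\sum_{j<n}|x_j-x_{j+1}|+S_0(x_n), \tag{17}
\end{equation}
where $S_0(x)$ is $|x|$ for PED and $\theta_0\cdot x$ for DLEED. The
amplitude $A_\kappa$ includes the factor
$e^{-i\kappa(\theta^l-\theta)\cdot x_1}$, which tends to
$e^{-i(\omega_l\times\theta)\cdot x_1}$, and it converges in
$L^2(\rho^{\otimes n})$ by dominated convergence. In a pairing the powers
of $\kappa$ cancel. Every variable occurs in exactly two amplitudes, so
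repeated use of the Cauchy-Schwarz inequality bounds the integral of
their product by the product of their $L^2$ norms. This bounds each
moment uniformly in $\kappa$, $s$ and the directions. It also allows us
to replace the amplitudes by their limits.

What is left is the integral of a fixed integrable function against
$e^{i\kappa\Theta_*}$, where $\Theta_*$ is a signed sum of the phases
(17). This phase is real analytic on the connected open set where all
the points are distinct and nonzero. If it is not constant, its gradient
is nonzero almost everywhere. The image of the integrable function under
$\Theta_*$ then has a density on the line, and the integral tends to
zero by the Riemann-Lebesgue lemma.

Suppose that $\Theta_*$ is constant. The net coefficient of each
distance $|x-x'|$ must vanish, because no other term is singular at a
generic point with $x=x'$. So each link of a chain is shared with a chain
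of the opposite sign. Since a point belongs to only two chains,
consecutive links are shared with the same partner. A chain with $n\ge2$
therefore coincides with a conjugate chain, in the same or the reversed
order. The reversed order requires $S_0(x)+\theta\cdot x$ or
$S_0(x)+\theta'\cdot x$ to be constant, which has been excluded. The same
order requires the two chains to have the same direction, $\theta$ or
$\theta'$. Chains with $n=1$ can only be paired among themselves. If the
signs are opposite, the directions must again agree. If the signs are
equal, $2S_0$ must be linear with gradient equal to the sum of the two
directions. This forces both to be $\theta_0$, which is also excluded.

The surviving terms are exactly those of Wick's rule. By the method of
moments, the $Y_n(\theta^l)$ and $Y_n(\theta'^l)$ converge jointly to
circular Gaussian variables. The limits are independent for different
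$n$, and those at $\theta$ are independent of those at $\theta'$. At
order $n$ their covariance is Eq.~(6) with $\cL^{n-1}J_0$ in place of
$J$. The same computation gives
\begin{align}
\lim\int\E|W_n(c_n(y;\cdot))|^2\nu(dy)&\le C\beta^n,\notag\\
\lim\int\E|W_{n+1}(g(y,\cdot)c_n)|^2\nu(dy)&\le C\beta^n, \tag{18}\\
\lim\int\E|W_{n+1}(v_\theta c_n)|^2d\theta&\le C\beta^n .\notag
\end{align}
In the first two lines the chain and its conjugate share the endpoint
$y$, so only the identical order survives. The first and third limits
equal $b\int\rho\,\cL^nJ_0$. The second has the extra bounded weight
$b\int\rho(y)|y-x|^{-2}dy$ in this integral. The factor $n!$ has thus
disappeared in the limit.

We can now compare with the exact solution. Fix $|s|<1$ and an integer
$M$, and take as trial amplitudes
\begin{equation}
\tilde q_j=\tau\varphi(y_j;\Pi-y_j),\quad
\varphi(y;\Pi)=\sum_{n=0}^MW_n(c_n(y;\cdot)). \tag{19}
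\end{equation}
This is a truncated form of the sum over self-avoiding paths used in the
formal theories of Foldy and Twersky.\cite{foldy,twersky} By Mecke's
formula, $\E\|\Gamma\tilde q-u\|^2=\int\E|r(y)|^2\nu(dy)$, where
\[
r(y)=\varphi(y;\Pi)-u(y)
-\tau\sum_{x\in\Pi}g(y,x)\,\varphi(x;\Pi-x+y).
\]
Equations (13) and (14) give exactly $r=r_1-r_2$, with
\begin{align}
r_1={}&\epsilon_0(y)+\tau\sum_{n=1}^MW_n\big(\epsilon_1(y,\cdot)c_{n-1}\big)
\notag\\
&-\tau W_{M+1}\big(g(y,\cdot)c_M\big), \tag{20}\\
r_2={}&\tau\sum_{n=1}^M\sum_{j=1}^n\Big[W_n\big(g(y,\cdot)c_n^j\big)
\notag\\
&+W_{n-1}\Big(\int g(y,x)c_n^j(x;\cdot)\nu(dx)\Big)\Big]. \tag{21}
\end{align}
Here $c_n^j$ is $c_n$ with $x_j$ set equal to $y$. We estimate the mean
square of each term, integrated over $y$ against $\nu$. In Eq.~(20) the
first term tends to zero. By Eq.~(16), the $n$th term of the sum
contributes at most
\[
n!\,b\int\rho(x)\,\cL^{n-1}J_0(x)
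\int|\epsilon_1(y,x)|^2\nu(dy)\,dx ,
\]
which tends to zero by dominated convergence. The last term is
controlled by Eq.~(18).

Equation (21) contains the paths that return to the atom at $y$. Since
$\int|g(y,x)|^2\nu(dx)\le C$, its first term contributes
$O\big(\kappa^{2n}(\Lambda/\kappa)^{2n+2}\big)$, which tends to zero. The
kernel of the second term is $\tau\,TK(y,x_1)\,c_{n-1}(x_1;x_2,\dots,x_n)$
at $x_j=y$. For $j\ge2$ we use $\iint|TK|^2d\nu\,d\nu\le C\kappa^2$ and
the first bound in Eq.~(16). There are $n-2$ further variables, so the
contribution is $O\big(\kappa^{2n-2}(\Lambda/\kappa)^{2n}\big)$, which
also tends to zero. For $j=1$ the kernel contains
\[
TK(y,y)=b\int_{|x-y|>1/\Lambda}
\frac{e^{2i\kappa|x-y|}}{|x-y|^2}\,a(x,y)\rho(x)\,dx .
\]
This is bounded by $C$ and tends to zero for each $y$, by the
Riemann-Lebesgue lemma in the radial variable. The second bound in
Eq.~(16) and dominated convergence dispose of this term. Altogether,
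\begin{equation}
\limsup_{\kappa\to\infty}\E\|\Gamma\tilde q-u\|^2\le C\beta^M . \tag{22}
\end{equation}

The far field of the trial wave follows from Eq.~(14):
\begin{multline*}
\Phi\tilde q(\theta)=\tau\!\int\! v_\theta c_0\,d\nu+\sum_{n=1}^MY_n(\theta)\\
+\tau\sum_{n=1}^MW_n\big(\epsilon_2(\theta,\cdot)c_{n-1}\big)
+\tau W_{M+1}(v_\theta c_M).
\end{multline*}
The terms in the second line are estimated like those of Eq.~(20). For
PED the first term is $a_\theta(0)-1+\epsilon_2(\theta,0)$. For DLEED it
is $\tau b\kappa\int e^{i\kappa(\theta_0-\theta)\cdot x}a_{\rm in}\rho\,dx$.
As $a_{\rm in}\rho$ has an integrable gradient, this tends to zero
uniformly away from $\theta_0$. Let $D'$ be a closed neighbourhood of
$D$, which for DLEED still avoids $\theta_0$. Applying Eq.~(9) to
$w=\tilde q-q$ and using Eq.~(22), we obtain
\begin{equation}
\limsup_{\kappa\to\infty}\E\!\int_{D'}\Big|\Psi-m-\sum_{n=1}^MY_n\Big|^2d\theta
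\le C\Big(1+\frac1\gamma\Big)\beta^M . \tag{23}
\end{equation}
Rotations preserve $d\theta$, so the same bound holds on $D$ with each
$\theta^l$ as the argument.

Statement (i) follows. Take first $f$ bounded and Lipschitz, and replace
$\Psi$ by $m+\sum_{n\le M}Y_n$ in the first integral of Eq.~(7). Its
expectation converges to the corresponding Gaussian value. Its variance
tends to zero, because almost every pair $\theta,\theta'$ gives
independent limits. By Eq.~(23) the cost of the replacement vanishes as
$M\to\infty$, and the covariances then converge to Eq.~(6). For general
$f$ we use the elementary inequality
\[
|X|^2\,\mathbf{1}_{|X|>L}\le4|X-X'|^2+16L^{-2}|X'|^4 ,
\]
with $X$ the vector of exact amplitudes and $X'$ that of their
approximants. The fourth moments of $X'$ are bounded for each $M$.
Letting $\kappa$, $L$ and $M$ tend to infinity, in that order, shows that
$|z|>L$ contributes negligibly. On $|z|\le L$, $f$ is a uniform limit of
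Lipschitz functions.

For elastic atoms Eq.~(9) is lost, and we use analyticity in $s$ instead.
The idea is related to the Poisson kernel of statistical scattering
theory.\cite{mello} For $|s|<1$, Mecke's formula, orthogonality and
Eq.~(18) give $\limsup\E\|\tilde q\|^2\le C|\tau|^2$ for every $M$.
Equations (9) and (22), with $M\to\infty$, transfer this bound to $q$.
The absorbed flux therefore obeys
\begin{equation}
\limsup_{\kappa\to\infty}\E\,\gamma\|q\|^2\le C(1-|s|^2). \tag{24}
\end{equation}
For a given cluster, $q=\tau(1-\tau G)^{-1}u$ is a rational function of
$s$ with no pole in the closed unit disc. Write $\Phi q=\sum_nF_ns^n$,
with $F_n\in L^2(d\theta)$. By Eq.~(8),
$\gamma\|q\|^2+\|\Phi q\|^2=\im\,u^*q$. The right side is harmonic in
$s$, so its average $\langle\cdot\rangle_\lambda$ over the circle
$|s|=\lambda$ is the same for all $\lambda\le1$. For $\lambda<1$,
Parseval's identity gives
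\begin{multline}
\big\langle\|\Psi_s-\Psi_{\lambda s}\|^2\big\rangle_1
=\sum_n(1-\lambda^n)^2\|F_n\|^2\\
\le\sum_n(1-\lambda^{2n})\|F_n\|^2
=\big\langle\gamma\|q\|^2\big\rangle_\lambda . \tag{25}
\end{multline}
On that circle $\E\gamma\|q\|^2\le\E\|u\|^2/\gamma\le C/(1-\lambda^2)$ for
all $\kappa$. By Fatou's lemma and Eq.~(24), the upper limit of the
expectation of Eq.~(25) is at most $C(1-\lambda^2)$.

For bounded Lipschitz $f$, statement (i) and dominated convergence give
$\langle\Delta_\kappa\rangle_\lambda\to0$. The Gaussian term of Eq.~(7) is
continuous on $|s|\le1$, because the series for $J$ converges uniformly.
Letting $\lambda\to1$ proves (ii) for such $f$. General $f$ are handled
as before, with the average over $\delta$ included and $X'$ the
approximant at $\lambda s$. This completes the proof.

Several consequences for measured histograms can be read off. We take
$\tau\ne0$ and $D$ of positive measure, and understand the elastic case
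in the sense of (ii). For DLEED, $m=0$ and $\sigma>0$. The histogram of
$x=|\Psi(\theta)|^2/\sigma(\theta)$ therefore converges in probability to
the Porter-Thomas law $e^{-x}$. It is also common to divide all the
intensities by a single average. That average converges to
$\bar\sigma=\langle\sigma\rangle_D$, the mean of $\sigma$ over the
detector, and the limit becomes
\begin{equation}
P(x)=\Big\langle\frac{\bar\sigma}{\sigma}\,
e^{-x\bar\sigma/\sigma}\Big\rangle_D . \tag{26}
\end{equation}
Its second moment is $2\langle\sigma^2\rangle_D/\bar\sigma^2$, so it is
the Porter-Thomas law only when $\sigma$ is constant over the detector.
Note that the local law is the same for every $b$. This includes thin
clusters, where $\beta$ is small and single scattering supplies almost
all of $\sigma$. Agreement with $\chi^2_2$ thus does not measure the
amount of MS.

For PED the direct wave survives, and the local law is that of
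$|m+Z|^2$. It is fully explicit for elastic atoms and a spherically
symmetric $\rho$. Let $\zeta=\mu\int_0^\infty\rho(r)dr$ be the optical
radius, so that $|m|^2=e^{-\zeta}$. The first inequality in Eq.~(5) is
now an equality. Integrating $J=J_0+\cL J$ against $\rho$ then gives
$\sigma=b|\tau|^2\int\rho J_0=1-e^{-\zeta}$. The intensity $x=|\Psi|^2$
has the limiting density
\begin{equation}
P(x)=\frac1\sigma\exp\Big(-\frac{x+e^{-\zeta}}{\sigma}\Big)\,
I_0\Big(\frac{2\sqrt{xe^{-\zeta}}}{\sigma}\Big), \tag{27}
\end{equation}
where $I_0$ is the modified Bessel function. This Rice law has the form
found diagrammatically in Ref.~\onlinecite{kogan}. Its mean is one and
its variance is $1-e^{-2\zeta}$. The total PED intensity therefore
reaches the Porter-Thomas law only as $\zeta\to\infty$.

The joint statistics also determine a correlation factor. Rotate the
cluster in a DLEED experiment about the incident beam, by the vector
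$\omega/\kappa$. The pattern rotates with it, so the two intensities $I$
and $I'$ are covered by Eq.~(7). In the limit, $I-I'$ is a Hermitian form
in two standard complex Gaussian variables, with eigenvalues
$\pm(\sigma^2-|\cC_\theta|^2)^{1/2}$. The difference of two independent
unit exponential variables has mean modulus one. Hence, in probability,
\begin{equation}
R_1=\frac{\int_D|I-I'|\,d\theta}{\int_DI\,d\theta}\to
\frac{\big\langle\sqrt{\sigma^2-|\cC_\theta(\omega\times\theta)|^2}
\big\rangle_D}{\bar\sigma}. \tag{28}
\end{equation}
By Eq.~(6), this curve rises linearly in $|\omega|$ from its minimum and
tends to one for large $|\omega|$. For this parameter it describes the
whole passage from correlated to uncorrelated patterns, which
Ref.~\onlinecite{av1} examined numerically for other parameters and
R-factors.

In summary, we have proved that the exact diffraction pattern of a
random cluster obeys Berry's Gaussian statistics at any fixed optical
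thickness, with the mean and covariance given by Eqs.~(3)--(6). The
Porter-Thomas law follows for DLEED, and a Rice law for PED. The proof is
restricted to $s$-wave atoms at Poisson positions, with a mean free path
much longer than the wavelength. It gives no rate of convergence, and for
elastic atoms it does not cover an individually prescribed phase shift.
The perfectly ordered surfaces of Refs.~\onlinecite{av1,av2} lie outside
its scope.

\end{document}
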